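\documentclass[11pt,reqno]{amsart}
\usepackage{fullpage,amsmath,amssymb,amsthm,mathrsfs}
\usepackage[colorlinks]{hyperref}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Qs}{{}^*\Q}
\newcommand{\calS}{\mathcal{S}}
\newcommand{\calM}{\mathcal{M}}
\newcommand{\calN}{\mathcal{N}}
\newcommand{\wW}{\widetilde{W}}
\newcommand{\Nloc}{N_{\mathrm{loc}}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\Prob}{Prob}
\DeclareMathOperator{\Spec}{Spec}

\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{conjecture}[equation]{Conjecture}

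\title{Global solubility for hypersurfaces of general type in products of projective spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Fisher, Ho and Park conjecture that almost all hypersurfaces with ample canonical class in a product of projective spaces over $\Q$ have no rational point. We deduce this from the Bombieri--Lang conjecture for every product of projective lines, and more generally for multidegree $(d_1,\ldots,d_k)$ in $\PP^{n_1}\times\cdots\times\PP^{n_k}$ whenever $d_i\geq 2n_i$ for all $i$, with equality at most once. We also find the exact exponent: of the forms with $m$ coefficients and height at most $H$, the number that are soluble is $H^{m-1+o(1)}$. Finally, we show unconditionally that the conjecture of Fisher, Ho and Park, taken over all its multidegrees, is equivalent to this sharp count.
\end{abstract}
\maketitle

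\section{Introduction}

Let $\mathscr{P}=\PP^{n_1}\times\cdots\times\PP^{n_k}$ have dimension at least $2$, and consider the integral forms $f$ on $\mathscr{P}$ of a fixed multidegree $\mathbf{d}=(d_1,\ldots,d_k)$. Such a form has $m=\prod_i\binom{n_i+d_i}{d_i}$ coefficients, and its \emph{height} is the largest of their absolute values. We call $f$ \emph{soluble} if the hypersurface $f=0$ has a rational point. Let $N(H)$ be the number of soluble forms of height at most $H$, and let $\Nloc(H)$ be the number with a point over every completion of $\Q$.

Poonen and Voloch \cite{PV} for $k=1$, and Fisher, Ho and Park \cite[Theorem 1.1]{FHP} in general, show that $\Nloc(H)$ is asymptotic to a positive multiple of $H^m$, except for plane conics. When $d_i\leq n_i$ for some $i$, they expect that $N(H)\sim\Nloc(H)$. For $k=1$ this is now a theorem of Browning, Le~Boudec and Sawin \cite{BLS}, completed for cubic surfaces by Browning and Zanoli \cite{BZ}. For large degrees they make the opposite prediction.

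\begin{conjecture}[{\cite[Conjecture 1.2(i)]{FHP}}]\label{conj:FHP}
If $d_i>n_i+1$ for all $i$, then $100\%$ of the everywhere locally soluble hypersurfaces of multidegree $\mathbf d$ in $\mathscr P$ fail the Hasse principle. Equivalently, $N(H)=o(H^m)$.
\end{conjecture}

The heuristic behind this conjecture suggests that $N(H)$ has order $H^{m-1}$. It cannot be smaller, since a form whose coefficient of $\prod_i x_{i0}^{d_i}$ vanishes is soluble.

There are results of this kind for other families. Bhargava \cite{Bha} shows that the proportion of soluble hyperelliptic curves tends to $0$ as the genus grows, and Dietmann and Marmon \cite{DM} treat Fermat equations assuming the $abc$ conjecture. In dimension at least $3$, however, a smooth hypersurface in $\mathscr P$ has no Brauer--Manin obstruction \cite[\S2]{FHP}. The individual counterexamples to the Hasse principle in $\PP^4$ given by Sarnak and Wang \cite{SW} already rest on Lang's conjectures. We use the weakest of these.

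\begin{conjecture}[Bombieri--Lang]\label{conj:BL}
If $Z$ is a variety of general type and of positive dimension over a number field $K$, then $Z(K)$ is not Zariski dense in $Z$.
\end{conjecture}

As reported in \cite{SU}, Alp\"oge announced a proof of Conjecture~\ref{conj:BL}, obtained with a colleague, on 7 December 2026. We have not checked that proof, so we keep the statement as a hypothesis. Although it says nothing about heights, it determines the exponent of $N(H)$.

\begin{theorem}\label{thm:main}
Assume Conjecture~\ref{conj:BL}, and suppose that
\begin{equation}\label{eq:range}
d_i\geq 2n_i\ \text{ for all } 1\le i\le k,\ \text{ with equality for at most one } i.
\end{equation}
Then $H^{m-1}\ll N(H)\ll_\eps H^{m-1+\eps}$ for every $\eps>0$.
\end{theorem}

Condition \eqref{eq:range} does not become stronger as the number of factors grows. It therefore covers the whole conjectured range for several classes of products.

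\begin{corollary}
Assume Conjecture~\ref{conj:BL}. Then Conjecture~\ref{conj:FHP} holds, with $N(H)=H^{m-1+o(1)}$,
\begin{enumerate}
\item[(i)] for $\mathscr P=(\PP^1)^k$ and $\mathscr P=\PP^2\times(\PP^1)^{k-1}$, for every $k$;
\item[(ii)] for all curves, and for all surfaces other than quintics in $\PP^3$.
\end{enumerate}
\end{corollary}

Theorem~\ref{thm:main} also applies to some boundary cases for which \cite{FHP} makes no prediction, such as curves of bidegree $(2,d)$ with $d\geq3$. Together with the results quoted above, it shows that in dimension at least $3$ a positive proportion of the hypersurfaces in the range \eqref{eq:range} fail the Hasse principle with no Brauer--Manin obstruction.

We do not prove Conjecture~\ref{conj:FHP} outside the range \eqref{eq:range}. We do show, unconditionally and with no restriction on the degrees, that it is as strong as the heuristic count, up to a factor $H^\eps$.

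\begin{theorem}\label{thm:equiv}
Fix any $\mathscr P$ and $\mathbf d$. Suppose that, for infinitely many $n$, the soluble forms of multidegree $(n+2,\mathbf d)$ on $\PP^n\times\mathscr P$ have density $0$. Then $N(H)=H^{m-1+o(1)}$. In particular, Conjecture~\ref{conj:FHP} is true if and only if $N(H)=H^{m-1+o(1)}$ in every case to which it applies.
\end{theorem}

The proofs combine many soluble forms into a single hypersurface in $\PP^n\times\mathscr P$. In Section~\ref{sec:geom} we study the subvarieties of such a hypersurface, using the variational method of Ein \cite{Ein} and Voisin \cite{Voi}; see \cite{CR,Yeo} for its use on products. That method is designed to show that all subvarieties are of general type, which is false here: a hypersurface of multidegree $(3,\ldots,3)$ in $(\PP^1)^k$ contains lines once $k\geq5$. We show instead that a suitable coordinate projection of the subvariety is of general type. In Section~\ref{sec:count} we prove that any set of $H^{m-1+\eps}$ forms supplies many fibres of a positive proportion of the hypersurfaces in $\PP^n\times\mathscr P$. This is a second moment argument with lattices, in the spirit of \cite{BLS}. In Section~\ref{sec:proofs} we conclude using the uniformity argument of Caporaso, Harris and Mazur \cite{CHM}, as extended in \cite{AV,Abr}.

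\section{Subvarieties of a generic hypersurface}\label{sec:geom}

In this section we work over an algebraically closed field $\K$ of characteristic $0$. We add to $\mathscr P$ a factor $\PP^{n_0}$, with a degree $d_0$. For $0\leq i\leq k$, put $\nu_i=d_i-n_i-1$, and let $S_i$ be the space of forms of degree $d_i$ on $\PP^{n_i}$. Let $V=S_0\otimes\cdots\otimes S_k$. We call $F\in V$ \emph{generic} if its coefficients are algebraically independent over $\Q$.

For $I\subset\{1,\ldots,k\}$, let $P_I=\PP^{n_0}\times\prod_{i\in I}\PP^{n_i}$. If $W$ is a closed subvariety of $\PP^{n_0}\times\mathscr P$, we write $W_I$ for its image in $P_I$. In particular $W_\emptyset\subset\PP^{n_0}$.

\begin{theorem}\label{thm:geom}
Assume \eqref{eq:range}, and let $F\in V$ be generic. Let $W$ be an irreducible closed subvariety of the hypersurface $F=0$ such that $\dim W_\emptyset>0$ and
\begin{equation}\label{eq:nu0}
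\nu_0>\codim(W_\emptyset,\PP^{n_0})+n_1+\cdots+n_k.
\end{equation}
Then $W_I$ is of general type for some $I\subset\{1,\ldots,k\}$.
\end{theorem}

For $J\subset\{1,\ldots,k\}$ we write $n(J)=\sum_{j\in J}n_j$, and similarly for other vectors. Condition \eqref{eq:range} gives
\begin{equation}\label{eq:nuJ}
\nu(J)\geq n(J)-1\quad\text{for all }J.
\end{equation}

\subsection{Preliminaries}

Write $F=\sum a_\alpha x^\alpha$, and extend the $a_\alpha$ to a transcendence basis of $\K/\Q$. Each $A=\sum A_\alpha x^\alpha\in V$ then gives a derivation $\partial_A=\sum A_\alpha\,\partial/\partial a_\alpha$ of $\K$. It acts on polynomials, and on the structure sheaf of each $P_I$, through the coefficients. By construction $\partial_AF=A$.

Let $L=\K(W)$, and let
\[
C_I=\ker\bigl(\Omega_{P_I/\K}\otimes L\to\Omega_{L/\K}\bigr).
\]
Since we are in characteristic $0$, this is the conormal space of $W_I$ at its generic point, with scalars extended to $L$. It is spanned by the $dh$, for $h$ a local equation of $W_I$. For $I'\subset I$ we have
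\begin{equation}\label{eq:conormal}
C_{I'}=C_I\cap(\Omega_{P_{I'}/\K}\otimes L).
\end{equation}
By the Leibniz rule, there is an $L$-linear map
\[
\kappa\colon C_I\to V^*\otimes L,\qquad \kappa(dh)(A)=(\partial_Ah)|_{W_I}.
\]
These maps are compatible with the inclusions $C_{I'}\subset C_I$, because the projections are defined over $\Q$.

Choose homogeneous coordinates in $L$ for the generic point $x=(x_0,\ldots,x_k)$ of $W$, and let $\xi_i\in S_i^*\otimes L$ be evaluation at $x_i$. Let $U_I\subset V^*\otimes L$ be the tensor product of the lines $L\xi_i$ for $i\in I\cup\{0\}$ and the spaces $S_i^*\otimes L$ for the remaining $i$.

\begin{definition}
A subset $I\subset\{1,\ldots,k\}$ is \emph{constrained} if $\kappa(C_I)\cap U_I\neq0$.
\end{definition}

The set $\{1,\ldots,k\}$ is constrained. Indeed, if $h$ is a dehomogenization of $F$, then $\kappa(dh)$ is a nonzero multiple of $\xi_0\otimes\cdots\otimes\xi_k$.

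\subsection{Choosing the projection}

From now on, $I$ is a minimal constrained set, possibly empty. Put $E=\kappa(C_I)$, and for $J\subset I$ put
\[
E_J=E\cap U_{I\setminus J},\qquad \beta(J)=\dim E_J-\dim E_\emptyset.
\]
Thus $E_\emptyset\neq0$.

\begin{lemma}\label{lem:beta}
We have $\beta(J)\leq\nu(J)$ for all $J\subset I$. Moreover, there is a subset $J^*\subset I$ such that $W_I\to W_{I\setminus J^*}$ is generically finite, and $\beta(J)\leq\nu(J)-1$ whenever $J\not\subset J^*$.
\end{lemma}

\begin{proof}
Let $J\subset I$ be nonempty, and choose a subspace $E'_J\subset C_I$ that $\kappa$ maps isomorphically onto $E_J$. Consider the projection
\begin{equation}\label{eq:proj}
E'_J\to\bigoplus_{j\in J}\Omega_{\PP^{n_j}/\K}\otimes L.
\end{equation}
By \eqref{eq:conormal}, a nonzero element of the kernel would lie in $C_{I\setminus J}$. Its image under $\kappa$ would be a nonzero element of $U_{I\setminus J}$, contrary to the minimality of $I$. So \eqref{eq:proj} is injective, and $\dim E_J\leq n(J)$. By \eqref{eq:nuJ},
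\[
\beta(J)\leq n(J)-1\leq\nu(J).
\]

Call a subset $J\subset I$ \emph{tight} if $\beta(J)=\nu(J)$. The empty set is tight. If $J$ is tight and nonempty, then $\dim E_J=n(J)$, so \eqref{eq:proj} is surjective. It follows that $\Omega_{P_I/\K}\otimes L$ and $\Omega_{P_{I\setminus J}/\K}\otimes L$ have the same image in $\Omega_{L/\K}$. Hence $W_I\to W_{I\setminus J}$ is generically finite.

Finally, $E_J\cap E_{J'}=E_{J\cap J'}$ and $E_J+E_{J'}\subset E_{J\cup J'}$. So if $J$ and $J'$ are tight, then
\[
\beta(J\cup J')\geq\beta(J)+\beta(J')-\beta(J\cap J')\geq\nu(J\cup J'),
\]
and $J\cup J'$ is tight. We take $J^*$ to be the largest tight set.
\end{proof}

\subsection{Constructing differential forms}

The spaces $C_I$, $E$ and $E_J$ are defined over $\K(W_I)$, and we now regard them as spaces over that field. Let $\phi\colon\wW\to W_I\subset P_I$ be a resolution of singularities. Let $H_i$ be the pullback to $\wW$ of the hyperplane class of $\PP^{n_i}$.

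Given an ordering $\pi=(i_1,\ldots,i_s)$ of $I$, put $J_t=\{i_1,\ldots,i_t\}$ for $0\le t\le s$, and define
\[
\rho^\pi_{i_t}=\beta(J_t)-\beta(J_{t-1}),\qquad \rho^\pi_0=\rho_0=\dim E-\dim E_I.
\]

\begin{lemma}\label{lem:effective}
For every ordering $\pi$, the divisor class
$K_{\wW}-\sum_{i\in I\cup\{0\}}(\nu_i-\rho^\pi_i)H_i$
is effective.
\end{lemma}

\begin{proof}
Let $c=\codim(W_I,P_I)$. Let $\calM$ be the cokernel of $T_{\wW}\to\phi^*T_{P_I}$, and let $\calN=\omega_{\wW}\otimes\phi^*\omega_{P_I}^{-1}$. The generic fibre of $\calM$ is dual to $C_I$. Wedging with the top exterior power of $d\phi$ gives a map
\begin{equation}\label{eq:wedge}
\textstyle\bigwedge^c\calM\to\calN,
\end{equation}
which is an isomorphism at the generic point.

Each $A\in V$ gives a global section $s_A$ of $\calM$, as follows. Locally $\wW$ is \'etale over an affine space, so $\partial_A$ extends locally to a derivation $\widetilde\partial$ of $\mathcal O_{\wW}$. The map
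\[
h\mapsto\phi^*(\partial_Ah)-\widetilde\partial(\phi^*h)
\]
is a $\K$-linear derivation, and hence a local section of $\phi^*T_{P_I}$. Two choices of $\widetilde\partial$ differ by a section of $T_{\wW}$, so the images in $\calM$ glue. The pairing of $s_A$ with $\eta\in C_I$ is $\kappa(\eta)(A)$.

Consider the filtration
\[
0\subset\ker\kappa\subset\kappa^{-1}(E_\emptyset)\subset\kappa^{-1}(E_{J_1})\subset\cdots\subset\kappa^{-1}(E_{J_s})\subset C_I.
\]
For each consecutive pair $C'\subset C''$ we choose global sections, of $\calM$ or a twist of it, that vanish on $C'$ and give a basis of $(C''/C')^*$.

\smallskip
(a) For $0\subset\ker\kappa$ we use global vector fields on $P_I$. This is possible because they generate $T_{P_I}$.

\smallskip
(b) For $\ker\kappa\subset\kappa^{-1}(E_\emptyset)$, write $E_\emptyset=\bigl(\bigotimes_{i\in I\cup\{0\}}\xi_i\bigr)\otimes U'$. Here $U'$ is a space of functionals on $\bigotimes_{i\notin I\cup\{0\}}S_i$, of dimension $R\geq1$. Choose monomials $u_1,\ldots,u_R$ in this tensor product that give a basis of $(U')^*$. We use the sections $s_{gu_1},\ldots,s_{gu_R}$, where $g\in\bigotimes_{i\in I\cup\{0\}}S_i$ is any form not vanishing identically on $W_I$.

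\smallskip
(c) Let $i\in I\cup\{0\}$. For linear forms $\ell,\ell'$ on $\PP^{n_i}$, and a form $B$ with $\ell B\in V$, consider
\[
(\phi^*\ell)\,s_{\ell'B}-(\phi^*\ell')\,s_{\ell B}\in H^0(\wW,\calM(H_i)).
\]
Its pairing with $\eta$ is the value of $\kappa(\eta)$ on the form $(\ell(x_i)\ell'-\ell'(x_i)\ell)B$. These forms span $(\ker\xi_i)\otimes\bigotimes_{j\neq i}S_j$. So when $i=i_t$, their common kernel in $E_{J_t}$ is $E_{J_{t-1}}$. We may therefore use $\rho^\pi_{i_t}$ such sections for the pair $\kappa^{-1}(E_{J_{t-1}})\subset\kappa^{-1}(E_{J_t})$. When $i=0$, their common kernel in $E$ is $E_I$, and we use $\rho_0$ of them for the last pair.

\smallskip
Applying \eqref{eq:wedge} to these $c$ sections gives a global section $\Delta_g$ of $\calN(\sum_i\rho_i^\pi H_i)$. In a basis of $C_I$ adapted to the filtration, $\Delta_g$ is the determinant of a block triangular matrix with invertible diagonal blocks. Only the diagonal block from (b) depends on $g$, and it is $g(x)$ times a fixed $R\times R$ matrix. Hence
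\[
\Delta_g=(\phi^*g)^R\Delta,
\]
where $\Delta$ is a nonzero rational section of $\calN(\sum_i(\rho^\pi_i-Rd_i)H_i)$ that is independent of $g$. The forms $g$ have no common zero, so $\Delta$ is regular everywhere. Thus
\[
K_{\wW}+\sum_{i\in I\cup\{0\}}(n_i+1+\rho_i^\pi-Rd_i)H_i
\]
is effective. The lemma follows because $R\geq1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:geom}]
Define $\sigma\in\R^I$ by $\sigma_i=\nu_i$ for $i\in J^*$, and $\sigma_i=\nu_i-1/k$ otherwise. By Lemma~\ref{lem:beta}, we have $\beta(J)\leq\sigma(J)$ for all $J\subset I$.

We claim that some convex combination of the vectors $(\rho^\pi_i)_{i\in I}$ is at most $\sigma$ in every coordinate. If not, then separating their convex hull from $\sigma-\R_{\geq0}^I$ gives $w\in\R_{\geq0}^I$ with $\sum_{i\in I} w_i\rho^\pi_i>\sum_{i\in I} w_i\sigma_i$ for all $\pi$. Choose $\pi$ with $w_{i_1}\geq\cdots\geq w_{i_s}$, and put $w_{i_{s+1}}=0$. Partial summation gives
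\[
\sum_{i\in I}w_i\rho_i^\pi=\sum_{t=1}^s(w_{i_t}-w_{i_{t+1}})\beta(J_t)\leq\sum_{t=1}^s(w_{i_t}-w_{i_{t+1}})\sigma(J_t)=\sum_{i\in I}w_i\sigma_i.
\]
This contradiction proves the claim.

By \eqref{eq:nu0} we also have $\rho_0\leq\codim(W_I,P_I)\leq\nu_0-1$. Taking the same convex combination of the classes in Lemma~\ref{lem:effective}, we find that $K_{\wW}$ is the sum of an effective $\R$-divisor class and
\[
H_0+\frac1k\sum_{i\in I\setminus J^*}H_i.
\]
This last class is the pullback of an ample class under the generically finite map $\wW\to W_{I\setminus J^*}$. So it is big, and therefore $K_{\wW}$ is big.
\end{proof}

\section{Counting polynomial values in a sparse set}\label{sec:count}

Fix integers $m\geq1$ and $b\geq0$, and a real number $0<\eps<1$. Put $r=4m+2$. Fix $n>r$ so large that $e=n+b$ satisfies
\begin{equation}\label{eq:nlarge}
\eps(e+3)>b+3,
\end{equation}
and put $q=n-r$. Implied constants in this section depend only on these data.

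For large $Y$, let $T=\lceil(2Y)^{1/(e+3)}\rceil$, so that $Y\asymp T^{e+3}$. A \emph{random polynomial} is an element of $\Z[z_1,\ldots,z_n]$ of degree at most $e$ whose coefficients are chosen independently and uniformly from $[-T^3,T^3]\cap\Z$. Let $\mathbf G=(G_1,\ldots,G_m)$ be a tuple of independent random polynomials.

\begin{proposition}\label{prop:hit}
There is a constant $c>0$ with the following property. Let $D\geq0$, let $Y$ be sufficiently large in terms of $D$, and let $\calS\subset\Z^m\cap[-Y,Y]^m$ be any set with $\#\calS\geq Y^{m-1+\eps}$. Then, with probability at least $c$, no nonzero polynomial in $\Q[z_1,\ldots,z_q]$ of degree at most $D$ vanishes on all of $\{t\in\Z^n:\mathbf G(t)\in\calS\}$.
\end{proposition}

\subsection{Values at one or two points}

Let $\mathcal B=\{T+1,\ldots,2T\}^n$. We write its elements as $t=(u,v)$, with $u\in\Z^q$ and $v=(v_1,\ldots,v_r)\in\Z^r$, and we set $v_0=1$. For $v\neq v'$, put
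\[
g=\gcd(v_1-v_1',\ldots,v_r-v'_r),\qquad \delta=\max_{0\leq j\leq r}|v_1v_j'-v_jv_1'|\geq1,\qquad w(v,v')=gT^2/\delta.
\]
Put $w(v,v)=T^2$.

\begin{lemma}\label{lem:prob}
Let $G$ be a random polynomial, let $t\neq t'$ lie in $\mathcal B$, and let $s,s'\in\Z\cap[-Y,Y]$. Then
\[
\Prob(G(t)=s)\asymp Y^{-1},\qquad \Prob(G(t)=s,\ G(t')=s')\ll w(v,v')\,Y^{-2}.
\]
\end{lemma}

\begin{proof}
Identify the polynomials of degree at most $e$ with $\Z^M$. Let $\Lambda_1$ be the lattice of those vanishing at $t$, and $\Lambda_2$ the lattice of those vanishing at both $t$ and $t'$. Over $\Q$, they are spanned by the monomial multiples of the $z_i-t_i$ and of the $(z_i-t_i)(z_j-t_j')$, respectively. (To see this for $\Lambda_2$, move the points to $0$ and $(1,0,\ldots,0)$ by an affine change of variables.) So each lattice has a fundamental domain of diameter $O(T^2)$.

It follows that a coset of $\Lambda_j$ has $O(T^{3(M-j)}/\det\Lambda_j)$ points in $[-T^3,T^3]^M$. There is a lower bound of the same order if the real affine span of the coset meets $[-T^3/2,T^3/2]^M$. Recall also that $\det\Lambda_j$ is the Euclidean norm of the vector of $j\times j$ minors of the evaluation matrix $\Z^M\to\Z^j$, divided by their greatest common divisor.

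For $j=1$ this gives $\det\Lambda_1\asymp T^e$. The equation $G(t)=s$ has the integral solution $G=s$. It also has the real solution $G=sz_1^e/t_1^e$, whose coefficient has size at most $T^3/2$. So its probability is $\asymp T^{-e-3}$.

For $j=2$, suppose first that $v\neq v'$. The minors include the numbers $v'_i-v_i$ for $1\le i\le r$, and the numbers $(v_1v_1')^{e-1}(v_1v_i'-v_iv_1')$ for $0\le i\le r$, $i\neq1$. Hence $\det\Lambda_2\geq T^{2e-2}\delta/g$. If $v=v'$, choose $i$ with $u_i\neq u_i'$. The minors $u'_i-u_i$ and $(u_iu_i')^{e-1}(u_i-u_i')$ give $\det\Lambda_2\geq T^{2e-2}$. In both cases $\det\Lambda_2\geq T^{2e}/w(v,v')$, which gives the second estimate.
\end{proof}

\begin{lemma}\label{lem:sum}
For each $v\in\{T+1,\ldots,2T\}^r$, we have $\sum_{v'}w(v,v')^m\ll T^r$, where $v'$ runs over the same set.
\end{lemma}

\begin{proof}
The term $v'=v$ contributes $T^{2m}$. For the other terms we use $w^m\leq g^{2m}+(T^2/\delta)^{2m}$. Each value of $g$ is less than $T$ and occurs $O((T/g)^r)$ times, so $\sum g^{2m}\ll T^r$.

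Fixing $v_1'$ first, we see that $\delta\leq Z$ holds for $O(T(Z/T+1)^{r-1})$ vectors $v'$. So the terms with $\delta\leq T$ contribute $O(T^{4m+1})$ to $\sum(T^2/\delta)^{2m}$. For $T\leq Z\le 4T^2$, the terms with $Z<\delta\leq 2Z$ contribute $O(T^r(Z/T^2)^{r-1-2m})$. Summing over dyadic $Z$ completes the proof.
\end{proof}

\subsection{The second moment}

\begin{proof}[Proof of Proposition~\ref{prop:hit}]
Call $t\in\mathcal B$ a \emph{hit} if $\mathbf G(t)\in\calS$, and let $R$ be the number of hits. By Lemma~\ref{lem:prob},
\[
\E R\asymp\mu:=T^nY^{-m}\#\calS\gg T^{\eps(e+3)-b-3}.
\]
This tends to infinity by \eqref{eq:nlarge}.

For $1\le p\leq T$, let $R_p$ be the number of ordered pairs of hits $(u,v),(u',v')$ with $u\equiv u'\pmod p$. Lemmas~\ref{lem:prob} and~\ref{lem:sum} give
\begin{equation}\label{eq:second}
\E R_p\ll\mu+(\#\calS)^2\,Y^{-2m}\,T^n(T/p)^q\,T^r=\mu+\mu^2p^{-q}.
\end{equation}
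Since $R_1=R^2$, the Paley--Zygmund inequality shows that $R\geq\frac12\E R$ with probability at least $2c$, for some constant $c>0$.

Suppose that a nonzero polynomial in $\Q[z_1,\ldots,z_q]$ of degree at most $D$ vanishes at all hits. Scale it to have coprime integer coefficients. Modulo a prime $p$ it has at most $Dp^{q-1}$ zeros, so $R^2\leq Dp^{q-1}R_p$ by Cauchy--Schwarz. By \eqref{eq:second} and Markov's inequality, the probability that such a polynomial exists and $R\geq\frac12\E R$ is
\[
\ll D\,(p^{q-1}\mu^{-1}+p^{-1}).
\]
This is less than $c$ if we choose first $p$ and then $Y$ large enough in terms of $D$.
\end{proof}

\section{Global solubility}\label{sec:proofs}

We apply Proposition~\ref{prop:hit} with $\calS$ the set of soluble forms of multidegree $\mathbf d$ and height at most $Y$. Homogenize the entries of $\mathbf G$ to degree $e$, and use them as the $m$ coefficients of a form on $\mathscr P$. This identifies the tuples $\mathbf G$ with the integral forms $F$ of multidegree $(e,\mathbf d)$ on $\PP^n\times\mathscr P$ of height at most $T^3$. If $\mathbf G(t)\in\calS$, then the hypersurface $F=0$ has a rational point above $(1:t)\in\PP^n$.

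The lower bound $N(H)\gg H^{m-1}$ was noted in the introduction, so only the upper bounds remain.

\begin{proof}[Proof of Theorem~\ref{thm:equiv}]
Suppose that $N(Y)\geq Y^{m-1+\eps}$ for some $0<\eps<1$ and arbitrarily large $Y$. Take $b=2$ and $D=0$ in Proposition~\ref{prop:hit}. For every sufficiently large $n$, the soluble forms of multidegree $(n+2,\mathbf d)$ on $\PP^n\times\mathscr P$ then have positive upper density. This proves the first assertion. The second follows because, if Conjecture~\ref{conj:FHP} applies to $\mathbf d$, then it also applies to $(n+2,\mathbf d)$.
\end{proof}

\subsection{A uniformity lemma}

We use Abramovich's fibered power theorem \cite[Theorem 0.1]{Abr}: if $\mathcal Z\to B$ is a smooth projective family of positive-dimensional varieties of general type over an irreducible complex variety, then some fibered power $\mathcal Z^s_B$ has a dominant rational map to a positive-dimensional variety of general type.

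Let $\Qs$ be the ultrapower of $\Q$ with respect to a nonprincipal ultrafilter on $\mathbb N$, and let $\K$ be an algebraic closure of $\Qs$. The next lemma restates the uniformity argument of \cite{CHM,AV}.

\begin{lemma}\label{lem:ultra}
Assume Conjecture~\ref{conj:BL}. Let $Z$ be an irreducible closed subvariety of a product of projective spaces over $\K$, with $\dim Z>0$. If the points of $Z$ with coordinates in $\Qs$ are Zariski dense, then $Z$ is not of general type.
\end{lemma}

\begin{proof}
Suppose that $Z$ is of general type. Being the closure of a set of $\Qs$-points, it is defined over $\Qs$. Replace it by a resolution over $\Qs$, in which the $\Qs$-points are still dense. Spread this out to a smooth projective family $\mathcal Z\to B=\Spec A$ of geometrically irreducible varieties of general type, where $A\subset\Qs$ is a finitely generated $\Q$-algebra. Since $\Q$ is algebraically closed in $\Qs$, the variety $B$ is geometrically integral. Hence so is each $\mathcal Z_B^s$.

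Every nonempty open subscheme $U\subset\mathcal Z^s_B$ pulls back to a nonempty open subset of $Z^s$, so $U(\Qs)\neq\emptyset$. By \L o\'s's theorem, $U(\Q)\neq\emptyset$. Thus $\mathcal Z_B^s(\Q)$ is Zariski dense for every $s$.

For some $s$, the complex variety $\mathcal Z_B^s$ dominates a positive-dimensional variety $Z'$ of general type. By spreading out and specializing, we may assume that $Z'$ and this map are defined over a number field $K$. Then $Z'(K)$ is Zariski dense, contrary to Conjecture~\ref{conj:BL}.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}

Suppose that $N(Y)\geq Y^{m-1+\eps}$ for some $0<\eps<1$ and arbitrarily large $Y$. In Section~\ref{sec:count}, take
\[
b=r+2+n_1+\cdots+n_k,
\]
and choose $n>r$ satisfying \eqref{eq:nlarge}. In Section~\ref{sec:geom}, take $n_0=n$ and $d_0=e$. Then $\nu_0=r+1+n_1+\cdots+n_k$.

Let $\Pi_1,\Pi_2,\ldots$ list the nonzero polynomials over $\Q$ in the coefficients of a form of multidegree $(e,\mathbf d)$. The zeros of each have density $0$. So for every $j$, Proposition~\ref{prop:hit} gives an integral form $F_j$ with the following properties:
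\begin{enumerate}
\item[(i)] $\Pi_i(F_j)\neq0$ for all $i\leq j$;
\item[(ii)] for each nonzero $Q\in\Q[z_1,\ldots,z_q]$ of degree at most $j$, the hypersurface $F_j=0$ has a rational point $((1:t),x)$ with $Q(t_1,\ldots,t_q)\neq0$.
\end{enumerate}
The sequence $(F_j)$ defines a form $F$ over $\Qs$, which is generic by (i).

Let $\Sigma$ be the set of $\Qs$-points $((1:t),x)$ on $F=0$. A nonzero polynomial in $\Qs[z_1,\ldots,z_q]$ is represented by a sequence of nonzero polynomials of bounded degree. By (ii), it does not vanish on all of $\Sigma$. Expanding coefficients in a basis of $\K$ over $\Qs$ gives the same conclusion for polynomials over $\K$. So the image of $\Sigma$ under $(t_1,\ldots,t_q)$ is Zariski dense in $\mathbb A^q_\K$.

Some irreducible component $W$ of the Zariski closure of $\Sigma$ therefore dominates $\mathbb A^q_\K$. Then $\dim W_\emptyset\geq q>0$ and $\codim(W_\emptyset,\PP^n)\leq r$, so \eqref{eq:nu0} holds. By Theorem~\ref{thm:geom}, some $W_I$ is of general type. It has positive dimension, since it maps onto $W_\emptyset$. But $\Sigma\cap W$ is dense in $W$, so the $\Qs$-points are dense in $W_I$. This contradicts Lemma~\ref{lem:ultra}. \qed

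\end{document}
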